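\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\cInd}{\mathrm{cInd}}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Spd}{\operatorname{Spd}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
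\newcommand{\bD}{\mathbb{D}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Metaplectic geometric Eisenstein series: finiteness theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove finiteness theorems and second adjointness for Eisenstein series and constant terms on the Fargues--Fontaine curve, for sheaves twisted by an arbitrary \'etale metaplectic cover of a reductive group. Over a $p$-adic field the degree of the cover may be divisible by $p$, and the sheaves may be motivic, with coefficients in any $\Z[1/p]$-algebra. The untwisted $\ell$-adic case is the main theorem of Hamann--Hansen--Scholze. Our proof uses neither the finiteness theorem of Dat--Helm--Kurinczuk--Moss nor geometric Satake.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

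\subsection{Prologue}
Hamann, Hansen and Scholze \cite{HHS} showed that the Eisenstein and constant term functors on the stack $\Bun_G$ of \cite{FS} share the finiteness properties of parabolic induction and Jacquet modules, and that they satisfy second adjointness. The latter result was found independently by Takaya \cite{Tak}. Both proofs take as input the theorem of Dat--Helm--Kurinczuk--Moss \cite{DHKM}, which rests on excursion operators.

A metaplectic cover of $G$ twists the category of sheaves on $\Bun_G$, and the twisted category contains the genuine representations of the covering group \cite{Zhao}. In this paper we extend the main theorem of \cite{HHS} to all such twists. Since \cite{DHKM} treats only linear groups, we replace it by a geometric argument.

\subsection{Main results}
Let $E$ be a nonarchimedean local field of residue characteristic $p$, and let $G/E$ be a connected reductive group. Let $A$ be a finite abelian group killed by an integer $n$ which is invertible in $E$. An \emph{\'etale metaplectic cover} of $G$ is a pointed map of \'etale stacks
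\[\mu:BG\to B^4A(1),\]
see \cite{Del,GL,Zhao}. It determines a topological central extension $\wt G$ of $G(E)$ by $A$. All Brylinski--Deligne covers arise in this way.

Fix a $\Z[1/p]$-algebra $\Lambda$ and a character $\zeta:A\to\Lambda^\times$. Integrating $\mu$ over the Fargues--Fontaine curve gives an $A$-gerbe on $\Bun_G$, and hence a category $D_\mu(\Bun_G)$ of twisted sheaves of $\Lambda$-modules. These may be motivic sheaves or, if $\Lambda$ is a $\Z_\ell$-algebra with $\ell\neq p$, $\ell$-adic sheaves. We call a sheaf \emph{admissible} if its stalks are admissible representations (Definition \ref{def:adm}). For $\mu=0$ these are the ULA sheaves of \cite{HHS}.

Let $P=MU$ be a parabolic subgroup with opposite $P^-=MU^-$. The gerbes on the two ends of
\[\Bun_M\xleftarrow{\ \mf q\ }\Bun_P\xrightarrow{\ \mf p\ }\Bun_G\]
have the same pullback to $\Bun_P$. We therefore have functors
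\[\Eis_{P!}=\mf p_!\mf q^*,\qquad \Eis_{P*}=\mf p_*\mf q^!,\qquad \CT_{P!}=\mf q_!\mf p^*,\qquad \CT_{P*}=\mf q_*\mf p^!\]
between $D_\mu(\Bun_M)$ and $D_\mu(\Bun_G)$. A superscript $\alpha$ denotes restriction to a connected component $\Bun_M^\alpha$.

\begin{theorem}[Theorem \ref{thm:adj}, Theorem \ref{thm:fin}, Corollary \ref{cor:dual}]\label{thm:main}
The following hold for all $G$, $\mu$, $P$, $\Lambda$ and $\zeta$ as above.
\begin{enumerate}
\item Compact objects are stable under $\Eis_{P!}$ and under each $\CT^\alpha_{P!}$.
\item Admissible objects are stable under $\CT_{P*}$ and under each $\Eis^\alpha_{P!}$ and $\Eis^\alpha_{P*}$.
\item The functor $\Eis_{P!}$ is canonically left adjoint to $\CT_{P^-!}$. Equivalently, $\CT_{P*}\cong\CT_{P^-!}$.
\item Bernstein--Zelevinsky and Verdier duality, which exchange $\mu$ and $-\mu$, satisfy
\[\bD_{\rm BZ}\Eis_{P!}\cong\Eis_{P^-!}\bD_{\rm BZ},\qquad \bD_{\rm Verd}\Eis_{P!}\cong\Eis_{P*}\bD_{\rm Verd},\qquad \bD_{\rm Verd}\CT_{P!}\cong\CT_{P*}\bD_{\rm Verd},\]
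the first on compact objects and the others on all objects.
\end{enumerate}
\end{theorem}

For $\mu=0$ and $\ell$-adic sheaves, this is \cite[Theorem 1.2.1]{HHS}. The normalized functors used there differ from ours by an invertible sheaf on $\Bun_M$, which is inverted on passing from $P$ to $P^-$. The restriction to components is necessary in general, as Remark \ref{rem:sharp} shows for $\Eis_{P!}$.

We now describe the proof. An induction on strata, as in \cite{HHS,Tak}, reduces (3) and the first half of (1) to Bernstein's stabilization theorem for covering groups over $\Z[1/p]$. Stabilization follows formally once parabolic induction is known to preserve compact objects. To prove this, we write parabolic induction as a direct summand of a composite
\[i_1^*\circ\mathsf T\circ i_{b!},\]
where $b$ is an ordinary point and $\mathsf T$ is a Hecke operator. All three factors preserve compactness for geometric reasons. There is no need for a twisted Satake equivalence: we build $\mathsf T$ from simple reflections at Iwahori level, changing the gerbe at each step.

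The remaining assertions depend on the Drinfeld compactification $j:\Bun_P\hookrightarrow\wt{\Bun}_P$. The gerbes coming from $\Bun_G$ and $\Bun_M$ are identified only on the open part, so $j_!\Lambda$ is a sheaf twisted by their difference. It can have monodromy around the boundary, even of order divisible by $p$.

\begin{theorem}[Theorem \ref{thm:ula}]
The twisted sheaf $j_!\Lambda$ is ULA over $\Bun_M$.
\end{theorem}

The point is to show that this monodromy is compatible with the contracting $\Gm$-action on Zastava spaces, after replacing the action by its $n$-th power.

\subsection{An application}
Let $i_b$ be the inclusion of a Harder--Narasimhan stratum, and let $i_{b\sharp}$ be the left adjoint of $i_b^*$.

\begin{theorem}[Corollary \ref{cor:glue}]
If $G$ is quasisplit, then for every $\mu$ and $b$, admissibility is stable under $i_{b\sharp}$ and compactness is stable under $i_b^!$.
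\end{theorem}

\subsection{Relation to other work}
The gerbe on $\Bun_G$ is described in the introduction of \cite{Zhao}, which also announces joint work with Gaisin, Imai and Koshikawa on a metaplectic spectral action. Covers of the groups $G_b(E)$ are studied in \cite{SZ}. Twisted Eisenstein series on algebraic curves were developed by Lysenko \cite{Lys}.

The passage from stabilization to second adjointness is due to Bernstein \cite{Ber}. For linear groups over $\Z[1/p]$, second adjointness was proved in many cases by Dat \cite{Dat} and in general in \cite{DHKM}. The untwisted formula for parabolic induction as a Hecke operator is used in the proof of \cite[Corollary IX.7.3]{FS} to compute $L$-parameters. The induction in \S\ref{sec:adj} is a version of Takaya's, and \S\ref{sec:ula} relies on the local models and the contraction argument of \cite{HHS}.

\subsection*{Notation}
Let $\mathbb F_q$ be the residue field of $E$. Let $C$ be a completed algebraic closure of $E$, with residue field $k$, and put $*=\Spd k$. For $S$ affinoid perfectoid over $k$, we write $X_S$ and $X_S^{\rm alg}$ for the adic and the schematic Fargues--Fontaine curve.

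For a small v-stack $Y$, the category $D(Y)$ is either the category $\mc D^{\rm oc}_{\rm mot}(Y,\Lambda)$ of \cite{SchMot}, or its base change along the $\ell$-adic realization as in \cite{HHS}. The category $\mc V=D(*)$ is compactly generated, and its compact objects are the dualizable ones. In the $\ell$-adic case $\mc V=D(\Lambda)$. We regard $\Hom$ as valued in $\mc V$. Relative to a map, ULA means suave in the sense of \cite{HM}. This property is v-local on the target and smooth-local on the source.

The results of \cite{FS} that we use are extended to motivic sheaves in \cite[\S\S2--3]{SchMot}. This includes hyperbolic localization, the Jacobian criterion, and the smoothness of Banach--Colmez spaces and Schubert cells. These are the sheaf-theoretic inputs to the results we quote from \cite[\S\S2.1, 5, 6.1]{HHS}, which therefore hold in either theory.

\section{Twisted sheaves and Eisenstein functors}

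\subsection{The metaplectic gerbe}
A \emph{cocycle} on an algebraic stack $Y$ over $E$ is a map $Y\to B^4A(1)$, that is, a point of the space $\tau^{\le0}(R\Gamma(Y,A(1))[4])$. Cocycles with support are defined in the same way. We write cocycles and gerbes additively.

\begin{lemma}
If $S$ is strictly totally disconnected, then
\[R\Gamma(X_S,A(1))=C^0(\pi_0S,\Z)\otimes R\Gamma(E,A(1)).\]
\end{lemma}

\begin{proof}
The tilt of $X_S\times_EC$ is $X'=(S\times_{\mathbb F_q}\Spa C^\flat)/\varphi_S^{\Z}$. By Hochschild--Serre, it suffices to show that $R\Gamma(X',\mathbb F_r)=C^0(\pi_0S,\mathbb F_r)$ for every prime $r$.

If $r\ne p$, then \cite[Theorem 19.5]{SchDia} shows that $S\times_{\mathbb F_q}\Spa C^\flat$ has the cohomology of $S\times_{\mathbb F_q}k=S\times\widehat{\Z}$. The Frobenius $\varphi_S$ acts on this cohomology by translation on $\widehat{\Z}$, which gives the claim.

If $r=p$, choose $E_0=\mathbb F_q(\!(t)\!)\subset C^\flat$. Then $X'$ is the base change to $C^\flat$ of the curve $X_{S,E_0}$, and $R\Gamma(X_{S,E_0},\mc O)=C^0(\pi_0S,E_0)$ by \cite[Proposition II.2.5]{FS}. This is computed by a \v Cech complex of $E_0$-Banach spaces, and completed tensor product with $C^\flat$ is exact. Hence $R\Gamma(X',\mc O)=C^0(\pi_0S,C^\flat)$. The Artin--Schreier sequence finishes the proof.
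\end{proof}

Since $E$ has cohomological dimension at most $2$ and $H^2(E,A(1))=A$, v-descent gives a natural map
\[\textstyle\int:R\Gamma(X_S^{\rm alg},A(1))\to R\Gamma(X_S,A(1))\to R\Gamma(S,A)[-2]\]
for every affinoid $S$. It sends cocycles to $A$-gerbes. We define the gerbe $\mc G$ on $\Bun_G$ by $\mc G(\mc E)=\int\mu(\mc E)$.

Let $Z\subset X_S^{\rm alg}$ be a relative effective Cartier divisor with completed ring $B_Z^+$. By formal gluing \cite[Theorem 6.4]{BM}, torsion \'etale cohomology with support in $Z$ is the same for $X_S^{\rm alg}$ and for $\Spec B_Z^+$. We obtain a local integral
\begin{equation}\label{eq:local}
\textstyle\int_Z:R\Gamma_Z(\Spec B_Z^+,A(1))\to R\Gamma(S,A)[-2].
\end{equation}
If $\mc E_1$ and $\mc E_2$ are identified away from $Z$, then $\mc G(\mc E_1)-\mc G(\mc E_2)=\int_Z(\mu(\mc E_1)-\mu(\mc E_2))$ depends only on the restriction of the modification to $\Spec B_Z^+$.

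\subsection{Twisted sheaves}
An $A$-gerbe $\mc K$ on $Y$ defines, through $\zeta$, a twisted form $D_{\mc K}(Y)$ of $D(Y)$; compare \cite[\S1.7]{GL}. We write $D_\mu$ for $D_{\mc G}$. The total space of $\mc K$ is a cohomologically smooth cover of $Y$, locally of the form $Y\times BA$, on which $\mc K$ is trivial. The six operations descend along this cover. Thus a map $f:Y'\to Y$ gives functors between $D_{f^*\mc K}(Y')$ and $D_{\mc K}(Y)$, tensor products add gerbes, and base change and the projection formula hold. A twisted sheaf is ULA over a base if it is so on a smooth cover trivializing the gerbe.

\begin{lemma}\label{lem:kernel}
Let $Y_1\xleftarrow{f_1}Y\xrightarrow{f_2}Y_2$ be $!$-able maps, with $f_1$ proper and representable in spatial diamonds. Let $\mc K_i$ be a gerbe on $Y_i$, and let $\mc S\in D_{f_2^*\mc K_2-f_1^*\mc K_1}(Y)$ be $f_2$-ULA. Then $f_{2!}(\mc S\otimes f_1^*-)$ preserves compact objects, and its right adjoint is $f_{1!}(\bD_{Y/Y_2}\mc S\otimes f_2^*-)$.
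\end{lemma}

\begin{proof}
We argue as in \cite[Lemma 6.1.6]{HHS}. The map $\bD_{Y/Y_2}\mc S\otimes f_2^*F\to\mc Hom(\mc S,f_2^!F)$ is an isomorphism, as can be checked after trivializing the gerbes. This gives the formula for the right adjoint, which visibly preserves colimits.
\end{proof}

We will use the following untwisted result twice.

\begin{theorem}[{\cite[Theorem 6.1.3]{HHS}}]\label{thm:contract}
Let $W\to W_0$ be partially proper, $!$-able and representable in locally spatial diamonds, with a $\Gm$-action that is totally attracting towards a section. Let $W_0\to Y$ be $!$-able. If a $\Gm$-equivariant sheaf on the complement of the section is ULA over $Y$, then so is its extension by zero to $W$.
\end{theorem}

Next we consider classifying stacks. For a profinite set $\Sigma$ we have $R\Gamma(\underline\Sigma\times *,A)=C^0(\Sigma,A)$. Away from $p$ this follows from \cite[Theorem 19.5]{SchDia}. At $p$ it follows by Artin--Schreier theory from $R\Gamma_v(\underline\Sigma\times *,\mc O)=C^0(\Sigma,k)$. To see this last equality, use the cover $\Spa k(\!(t^{1/p^\infty})\!)\to *$, whose \v Cech complex is contracted by taking the coefficient of $t^0$.

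Consequently, if $H$ is a locally pro-$p$ group, every $A$-gerbe on $[*/H]$ comes from a topological central extension $\wt H$ of $H$ by $A$. The same holds over $\Spd C$. The twisted category on $[*/H]$ is $D(\wt H)\otimes_{D(\Lambda)}\mc V$, where $D(\wt H)$ is the derived category of smooth $\Lambda$-representations on which $A$ acts by $\zeta$. The category $D(\wt H)$ has the compact generators
\[\sigma_K=\cInd_{AK}^{\wt H}\zeta,\]
where $K\subset\wt H$ is open and pro-$p$ with $K\cap A=1$. We call such $K$ \emph{small}, and identify them with their images in $H$. On the stratum $\Bun_G^1=[*/G(E)]$, the gerbe $\mc G$ gives the extension $\wt G$ attached to $\mu$, because $\int$ restricts to the invariant map on $R\Gamma(E,A(1))$.

\subsection{Eisenstein functors}\label{ss:eis}
If $G$ is not quasisplit, an induction on strata involves parabolics that are not defined over $E$. We therefore work with the following stacks.

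Let $G^*$ be the quasisplit inner form of $G_{\rm ad}$, so that $BG_{\rm ad}\simeq BG^*$. Fix a Borel pair in $G^*$, and let $\Delta$ be the set of Galois orbits of simple roots. For $I\subset J\subset\Delta$ we have standard Levi subgroups $M_I\subset M_J$ of $G^*$. We also have the standard parabolic $P^+_{IJ}\subset M_J$ with Levi $M_I$, and its opposite $P_{IJ}^-$. Put
\[\mf B_I=BG\times_{BG^*}BM_I,\qquad \mf B^\pm_{IJ}=BG\times_{BG^*}BP^\pm_{IJ}.\]
Let $\Bun_I$ and $\Bun^\pm_{IJ}$ be the stacks of maps from $X_S^{\rm alg}$ to these. They carry gerbes pulled back from $\Bun_\Delta=\Bun_G$.

\'Etale locally on $\Spec E$, the stacks $\mf B_I$ and $\mf B^\pm_{IJ}$ classify torsors under the corresponding subgroups of $G$. Dividing by the unipotent radical gives a retraction $\mf B^\pm_{IJ}\to\mf B_I$, and hence correspondences
\[\Bun_I\xleftarrow{\ \mf q^\pm\ }\Bun^\pm_{IJ}\xrightarrow{\ \mf p^\pm\ }\Bun_J.\]
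If $I$ is the type of a parabolic $P\subset G$ and $J=\Delta$, these are the correspondences for $P$ and $P^-$.

The retraction is an isomorphism on $R\Gamma(-,A(1))$, since $n$ is invertible in $E$. Hence the pullbacks of $\mu$ to $\mf B^\pm_{IJ}$ from $\mf B_I$ and from $\mf B_J$ are isomorphic, by a unique isomorphism restricting to the identity on $\mf B_I$. We may thus define
\[\Eis_{IJ}=\mf p^+_!\mf q^{+*}:D_\mu(\Bun_I)\to D_\mu(\Bun_J),\qquad \CT^-_{IJ}=\mf q^-_!\mf p^{-*}:D_\mu(\Bun_J)\to D_\mu(\Bun_I),\]
as well as the functors of the introduction. The open immersion $\Bun_I\to\Bun^+_{IJ}\times_{\Bun_J}\Bun^-_{IJ}$ gives a map $\eta:\mathrm{id}\to\CT^-_{IJ}\Eis_{IJ}$, and so maps
\[\theta_{IJ}(F,F'):\Hom(\Eis_{IJ}F,F')\to\Hom(F,\CT^-_{IJ}F').\]
The correspondences and the open immersions are compatible with composition, as in \cite[Proposition 3.2.2]{HHS}. By uniqueness, so are the isomorphisms of gerbes. Therefore both functors are transitive, and
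\begin{equation}\label{eq:trans}
\theta_{I\Delta}(F,F')=\theta_{IJ}(F,\CT^-_{J\Delta}F')\circ\theta_{J\Delta}(\Eis_{IJ}F,F').
\end{equation}

Each $\Bun_I$ is the stack of bundles for a reductive $E$-group. Indeed, embed $G$ in a group $G'$ with the same derived group and whose center is a torus. Twisting by a basic isocrystal turns $G'$ into a quasisplit group with adjoint group $G^*$. It turns $\Bun_I$ into the fiber of $\Bun_{M'}\to\Bun_{G'/G}$ over an isocrystal, where $M'$ is the Levi subgroup of type $I$. The map $\pi_1(M')\to\pi_1(G'/G)$ is surjective, so this isocrystal lifts to a basic element $b'\in B(M')$. Twisting again gives $\Bun_I\simeq\Bun_L$ with $L=\ker(M'_{b'}\to G'/G)$. Thus the geometric results of \cite{FS} apply to $\Bun_I$.

\subsection{Strata and compact objects}\label{ss:strata}
For $b\in|\Bun_J|$, let $G_b$ be the associated reductive group. We have the stratum $i_b:\Bun_J^b\to\Bun_J$ and the chart $\pi_b:\mc M_b\to\Bun_J$ of \cite[\S V.3]{FS}. Let $p_b$ and $q_b$ be their projections to $[*/G_b(E)]$. We recall three untwisted facts from \cite[Theorem IV.5.3, \S\S V.2--V.4]{FS} and \cite[\S\S2--3]{SchMot}; for (c), see also \cite[\S2.3]{Tak}.
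\begin{itemize}
\item[(a)] The map $p_b$ is cohomologically smooth, and $p_b^*$ is an equivalence, also after base change.
\item[(b)] The map $\pi_b$ is cohomologically smooth, and its image consists of generizations of $b$. The preimage of $\Bun^b_J$ is a closed section $s_b$ of $q_b$.
\item[(c)] After base change to $[*/K]$ with $K$ open and pro-$p$, the maps $q_{b*}\to s_b^*$ and $s_b^!\to q_{b!}$ are isomorphisms, and cohomology of the complement of $s_b$ commutes with direct sums.
\end{itemize}

Let $I\subset J$, and let $c\in|\Bun_I|$ be semistable with image $b\in|\Bun_J|$. Write $\nu_c$ for the Newton point of the image of $c$ in $\Bun_{M_I}$. We say that $c$ has \emph{type} $+$, $-$ or $0$ relative to $J$ if $\langle\beta,\nu_c\rangle$ has that sign for all $\beta\in J\setminus I$. The preimages of $\Bun_I^c$ in $\Bun^\pm_{IJ}$ are then as follows:
\[\begin{array}{c|cc}
\text{type}&\Bun^+_{IJ}&\Bun^-_{IJ}\\ \hline
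+&\mc M_b&\Bun_J^b\\
-&\Bun_J^b&\mc M_b\\
0&{[*/Q(E)]}&{[*/Q^-(E)]}
\end{array}\]
In the first two rows $G_c=G_b$. In the last, $b$ is semistable and $Q,Q^-$ are opposite parabolics of $G_b$ with Levi $G_c$.

By Harder--Narasimhan reduction, every $b$ comes from a pair $(I,c)$ of type $-$, with $I=J$ if $b$ is semistable. By \S\ref{ss:eis}, the gerbes on $\Bun_J^b$ and on $\mc M_b$ are therefore pulled back from a single gerbe on $[*/G_b(E)]$. It corresponds to an extension $\wt G_b$, and it is trivial on $[*/K]$ for small $K\subset\wt G_b$. Hence (a)--(c) apply to twisted sheaves. In particular $D_\mu(\Bun_J^b)=D(\wt G_b)\otimes\mc V$.

\begin{proposition}\label{prop:compact}
The functor $i_b^*$ has a fully faithful left adjoint $i_{b\sharp}$, which agrees with $\pi_{b!}q_b^*$ up to an invertible twist on the source. The category $D_\mu(\Bun_J)$ is compactly generated. An object is compact if and only if it has finite support and compact stalks.
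\end{proposition}

\begin{proof}
By (b) and (c), the right adjoint of $\pi_{b!}q_b^*$ is $s_b^*\pi_b^!$, which is $i_b^*$ up to an invertible twist. The left adjoint of $i_b^*$ is fully faithful because its right adjoint $i_{b*}$ is.

For small $K$, let $f$ be the smooth map from $\mc M_b\times_{[*/G_b(E)]}[*/K]$ to $\Bun_J$, and let $f^\circ$ be its restriction to the complement of the section. Write $f_\natural$ for the left adjoint of $f^*$. By (c), both $f_\natural\Lambda$ and $f^\circ_\natural\Lambda$ are compact. By (b), the cone of $f^\circ_\natural\Lambda\to f_\natural\Lambda$ is $i_{b!}\sigma_K$. Thus $i_{b!}$ preserves compactness. By excision, the objects $i_{b!}\sigma$ with $\sigma$ compact generate the category, and the criterion follows.
\end{proof}

\begin{definition}\label{def:adm}
An object $F$ is \emph{admissible} if $(i_b^*F)^K\in\mc V$ is dualizable for all $b$ and all small $K\subset\wt G_b$.
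\end{definition}

Since $(i_b^*F)^K=\Hom(i_{b\sharp}\sigma_K,F)$, this holds if and only if $\Hom(F',F)$ is dualizable for every compact $F'$. So if a $\mc V$-linear functor preserves compactness, its right adjoint preserves admissibility.

\section{Parabolic induction as a Hecke operator}

The goal of this section is Theorem \ref{thm:stab}, a statement about Hecke algebras. We use motivic sheaves throughout. In \S\S\ref{ss:hecke}--\ref{ss:ord} we assume that $G$ is semisimple and simply connected.

\subsection{Twisted Hecke operators}\label{ss:hecke}
Hecke operators live on $\Bun_{G,C}=\Bun_G\times\Spd C$. The category $D(\Spd C)$ is generated by dualizable objects, and its unit is compact with endomorphisms $\Lambda$ \cite{SchBerk}.

\begin{lemma}\label{lem:C}
Pullback along $f:\Bun_{G,C}\to\Bun_G$ preserves compact twisted sheaves, and so does restriction from $\Bun_{G,C}$ to $\Bun^1_{G,C}$.
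\end{lemma}

\begin{proof}
By (a) and excision, $D_\mu(\Bun_{G,C})$ is generated under colimits by the objects $F\boxtimes F'$ with $F$ compact and $F'\in D(\Spd C)$ dualizable. These have compact restriction to $\Bun^1_{G,C}$. So both claims follow if $f_*$ preserves colimits.

As a map of arc-stacks, $\Spd C\to*$ factors as a proper map $f_1:\Spd C\to *'$ to the stack of norms, followed by the $\mathbb R_{>0}$-torsor $f_2:*'\to *$. The functor $f_2^*$ is an equivalence, and it stays fully faithful after base change; see the proof of \cite[Theorem 2.8]{SchMot}. Base change to $\Bun_G$. By the projection formula, $f_{1*}(F\boxtimes F')$ lies in the image of $f_2^*$. Since $f_{1*}$ preserves colimits, it takes all its values in this image. Hence $f_2^*f_*=f_{1*}$, and $f_*$ preserves colimits.
\end{proof}

Let $x$ be the divisor given by the untilt over $C$. Put $O=B^+_{\rm dR}(C)$, with uniformizer $\xi$ and fraction field $\bK$. Choose an $E$-rational central cocharacter $\lambda$ of $M$ which is divisible by $n$ and has positive weights on $U$. Choose a maximal torus $T\subset M$, with normalizer $N_T$ and absolute Weyl group $W_G$. It splits over $O$.

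Let $\mc I\supset T_O$ be an Iwahori group scheme mapping to $G_O$. For a simple affine reflection $s$ with lift $\dot s\in N_T(\bK)$, let $\mc I_s$ be the Bruhat--Tits group scheme with $L^+\mc I_s=L^+\mc I\cap\dot sL^+\mc I\dot s^{-1}$. Let $\varpi:\mc Y\to\Bun_{G,C}$ be the stack of bundles with $\mc I$-structure at $x$. It is a bundle of flag varieties. For $w$ in the affine Weyl group, let $h_1,h_2:\Hk_w\to\mc Y$ be the correspondence of modifications in relative position $w$.

\begin{proposition}\label{prop:hecke}
Let $w$ be the shortest element of $W_G\lambda(\xi)^{-1}W_G$. There is an isomorphism between the two pullbacks of $\mc G$ to $\Hk_w$ for which the functor
\[\mathsf T=\varpi_!h_{1!}h_2^*\varpi^*:D_\mu(\Bun_{G,C})\to D_\mu(\Bun_{G,C})\]
preserves compact objects.
\end{proposition}

\begin{proof}
\emph{Step 1: extending the cocycle.} For $\mc Q\in\{T_O,\mc I,\mc I_s\}$, an \emph{extension} will mean a cocycle on $B\mc Q$ together with an isomorphism to the pullback of $\mu$ over $\bK$. By purity, the cohomology of $B\mc Q$ with coefficients in $A(1)$ and support in the special fiber is $R\Gamma(B\mc Q_C,A)[-2]$. The group $\mc Q_C$ is the semidirect product of $T_C$ and a connected unipotent group. So restriction to $BT_O$ is an isomorphism on cohomology with support, and therefore
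\[R\Gamma(B\mc Q,A(1))=R\Gamma(B\mc Q_\bK,A(1))\times_{R\Gamma(BT_\bK,A(1))}R\Gamma(BT_O,A(1)).\]
Thus restriction identifies the extensions for $\mc I$, for $\mc I_s$ and for $T_O$. Let $\tau_0$ be the extension pulled back from $BG_O$.

Conjugation gives a right action of $N_T(\bK)$ on the isomorphism classes of extensions for $T_O$. The subgroup $N_T(O)$ fixes $\tau_0$. An element of $T(\bK)$ only changes the isomorphism over $\bK$, and it does so through a homomorphism $T(\bK)\to H^3(BT_\bK,A(1))$. The target is killed by $n$, so $\lambda(\xi)$ acts trivially. Choose a reduced expression $w=s_1\cdots s_r$, and put $\tau_i=\tau_0\cdot\dot s_1\cdots\dot s_i$. We conclude that $\tau_r\cong\tau_0$.

\emph{Step 2: gerbes.} Define a gerbe on $\mc Y$ by $\mc G_i=\varpi^*\mc G+\int_x(\tau_i-\tau_0)$. Fix $i$ and write $s=s_i$. The closure $\overline{\Hk}_s=\Hk_s\cup\Hk_1$ is a $\mathbb P^1$-bundle over $\mc Y$ under either projection. On it we have
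\[\textstyle\mc K_i:=h_1^*\mc G_{i-1}-h_2^*\mc G_i=\int_x(h_1^*\tau_{i-1}-h_2^*\tau_i).\]
By \eqref{eq:local}, this gerbe is pulled back from the local Hecke stack $L^+\mc I\backslash LG/L^+\mc I$. The stratum of $s$ in that stack classifies $\mc I_s$-torsors. By Step 1, the extensions for $\mc I_s$ obtained from $\tau_{i-1}$ and $\tau_i$ along the two projections are isomorphic. So $\mc K_i$ has a trivialization on $\Hk_s$, again pulled back from the local Hecke stack. It defines a functor
\[\mathsf T_i=h_{1!}h_2^*:D_{\mc G_i}(\mc Y)\to D_{\mc G_{i-1}}(\mc Y).\]

\emph{Step 3: compactness.} We claim that the extension by zero of $\Lambda$ from $\Hk_s$, viewed in $D_{\mc K_i}(\overline{\Hk}_s)$, is $h_1$-ULA. By Step 2, the situation is v-locally on $\mc Y$ a base change of a gerbe on $\mathbb P^1_C$ trivialized away from $0$. The gerbe is trivial on a small open disc around $0$. There our sheaf is the extension by zero of the local system attached to $\zeta$ and an $A$-torsor on the punctured disc.

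After shrinking the disc, this torsor is induced from the Kummer cover $u\mapsto u^n$. Indeed, a $\mu_n$-torsor on a closed annulus is given by a unit $cu^m(1+h)$, where $|h|<1$ and $h$ has no constant term. The unit $1+h$ is an $n$-th power on a subannulus whose radii differ from the original ones by a factor depending only on $n$. Now let the inner radius tend to $0$.

A Kummer torsor on $\mathbb A^1_C\setminus\{0\}$ is equivariant for the action $z\cdot u=(z^\sharp)^nu$ of $\Gm$. The claim therefore follows from Theorem \ref{thm:contract}.

By Lemma \ref{lem:kernel}, each $\mathsf T_i$ preserves compactness. So do $\varpi^*$ and $\varpi_!$, since $\varpi$ is proper and smooth. The composite of the correspondences $\Hk_{s_i}$ is $\Hk_w$, and $\mc G_r\cong\mc G_0=\varpi^*\mc G$. We may thus take $\mathsf T=\varpi_!\mathsf T_1\cdots\mathsf T_r\varpi^*$.
\end{proof}

\subsection{The ordinary locus}\label{ss:ord}
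For $y\in LG/L^+G$, let $\mc E_y$ be the corresponding modification of the trivial bundle. Put $y_0=\lambda(\xi)^{-1}L^+G$. Then $\mc E_{y_0}=\lambda_*\mc O(1)$. Its Harder--Narasimhan reduction is the evident $P$-reduction, and its class $b$ satisfies $G_b=M$. The stabilizer of $y_0$ in $L^+G$ has image $P_C$ in $G_C$, and its stabilizer in $G(E)$ is $P(E)$.

\begin{lemma}\label{lem:ord}
The preimage of $\Bun_G^b$ in the orbit $L^+G\cdot y_0$ is $G(E)\cdot y_0=\underline{G(E)/P(E)}$.
\end{lemma}

\begin{proof}
The first space is locally closed and the second is closed, so it suffices to compare geometric points. Let $y$ be a point of the orbit with $\mc E_y\cong\mc E_{y_0}$. Let $\chi$ be the character $\det\operatorname{Lie}U$ of $P$. By the degree of a $P$-bundle we mean the degree of its pushout along $\chi$.

The Harder--Narasimhan reduction of $\mc E_y$ has degree $\langle\chi,\lambda\rangle$. It induces a $P$-reduction of the trivial bundle, of degree $d$ say. This is a map from the curve to $G/P$, and $-d$ is the degree of the pullback of the anticanonical bundle. So $d\le0$. If $d=0$, the map is constant with value in $(G/P)(E)=G(E)/P(E)$, because the global functions on the curve are $E$.

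Trivialize this reduction on the formal disc at $x$. Let $N\supset U$ be the unipotent radical of a Borel subgroup containing $T$. In the new trivialization, $y$ lies in $LN\cdot\nu(\xi)^{-1}L^+G$ for a cocharacter $\nu$ of $T$, and
\[\langle\chi,\lambda\rangle=d+\langle\chi,\nu\rangle.\]
By \cite[4.4.4]{BT}, $\nu$ lies in the convex hull of $W_G\lambda$, and $LN\cdot y_0\cap L^+G\cdot y_0=\{y_0\}$. On this convex hull, $\chi$ attains its maximum only at $\lambda$. Hence $d=0$ and $\nu=\lambda$. After translating by $G(E)$, the reduction of the trivial bundle is the standard one, and no change of trivialization is needed. Then $y=y_0$.
\end{proof}

The group $U(E)$ is nilpotent and uniquely $n$-divisible, so every central extension of it by $A$ splits uniquely. We use this to regard $U(E)$ and $U^-(E)$ as subgroups of $\wt G$, and we write $\Ind=\Ind_{\wt P}^{\wt G}$ for unnormalized induction.

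\begin{proposition}\label{prop:ind}
For small $K_M\subset\wt M$, the object $\Ind\,\sigma_{K_M}$ is compact in $D(\wt G)$.
\end{proposition}

\begin{proof}
The fiber of $\varpi h_1:\Hk_w\to\Bun_{G,C}$ over the trivial bundle is $L^+G/(L^+\mc I\cap\dot wL^+\mc I\dot w^{-1})$. Since $w$ is shortest in its double coset, this is the pullback of the fibration $\Fl_G\to G_C/P_C$ along $L^+G\cdot y_0\to G_C/P_C$. Here $\Fl$ denotes the full flag variety. By Lemma \ref{lem:ord}, the part of $\Hk_w$ over $\Bun^1_G\times\Bun_G^b$ is therefore $[\Fl_M/P(E)]$. The group $P(E)$ acts through $M(E)$, and the maps to $[*/G(E)]$ and $[*/M(E)]$ are the evident ones.

The variety $\Fl_M$ is proper, connected and simply connected. So the isomorphism of gerbes from Proposition \ref{prop:hecke} descends to $[\Spd C/P(E)]$. It identifies $\wt P$ with the pullback of $\wt G_b$ to $P(E)$. By uniqueness of the splitting over $U(E)$, it comes from an isomorphism $\wt M\cong\wt G_b$. Base change now gives
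\[i_1^*\mathsf T\,i_{b!}\sigma_{K_M}\cong\Ind\bigl(\sigma_{K_M}\otimes R\bigr),\]
where $R$ is the pushforward of $\Lambda$ along $[\Fl_M/M(E)]\to[\Spd C/M(E)]$. The left side is compact by Proposition \ref{prop:compact}, Lemma \ref{lem:C} and Proposition \ref{prop:hecke}.

The unit $\Lambda\to R$ has a $K_M$-equivariant retraction: project onto the invariants of the pro-$p$ group $K_M$, then restrict to a point of $\Fl_M$. Hence $\sigma_{K_M}$ is a direct summand of $\sigma_{K_M}\otimes R$. So $\Ind\,\sigma_{K_M}$ is compact in $D(\wt G)\otimes D(\Spd C)$. The functor from $D(\wt G)$ to this category is fully faithful and preserves colimits, so it reflects compactness.
\end{proof}

\subsection{Stabilization}
Now let $G$ be any reductive group, and let $\wt G$ be \emph{any} topological central extension of $G(E)$ by $A$. Let $\mc H$ be its Hecke algebra over $\Z[1/p]$, and write $e_K$ for the normalized Haar measure of a pro-$p$ subgroup $K$.

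Consider a central element $z\in\wt M$ such that conjugation by $z$ contracts $U^-(E)$ and conjugation by $z^{-1}$ contracts $U(E)$. Such elements exist, because the $n$-th power of a lift of a central element of $M(E)$ is central. Call a small subgroup $K\subset\wt G$ \emph{good} if
\[K=K^+K_MK^-,\qquad z^{-1}K^+z\subset K^+,\qquad zK^-z^{-1}\subset K^-,\]
where the three factors are the intersections of $K$ with $U(E)$, $\wt M$ and $U^-(E)$. Lifts of deep Moy--Prasad subgroups at a point of the building of $M$ are good. Put $t=e_Kze_K$ and $K^-_m=z^{-m}K^-z^m$. Then
\begin{equation}\label{eq:tm}
t^m=z^me_{K_m^-}e_{K^+}e_{K_M}.
\end{equation}
This gives Jacquet's lemma: for every smooth representation $V$, the projection $V\to V_{U^-}$ identifies $(V_{U^-})^{K_M}$ with $\colim(V^K,t)$.

Apply the lemma, with $U$ and $U^-$ exchanged, to the left translation action on compactly supported functions on $\wt G$. We get
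\begin{equation}\label{eq:colim}
\Ind\,\sigma_{K_M}=\colim\bigl(\sigma_K\xrightarrow{\,t\,}\sigma_K\xrightarrow{\,t\,}\cdots\bigr).
\end{equation}
Up to a unit, the first map $\iota:\sigma_K\to\Ind\,\sigma_{K_M}$ sends the generator to the $K$-invariant function supported on $AU(E)K$ with value $1$ at the identity.

\begin{theorem}\label{thm:stab}
There are an element $z$ and a neighborhood basis of good subgroups $K$, for each of which $t^m\in\mc Ht^{m+1}\cap t^{m+1}\mc H$ when $m$ is large.
\end{theorem}

\begin{proof}
We prove that $t^m\in\mc Ht^{m+1}$. The other relation follows by applying this to $(P^-,z^{-1})$ and using the anti-involution $g\mapsto g^{-1}$.

Suppose first that $G$ is simply connected and that $\wt G$ comes from an \'etale metaplectic cover. Let $z$ be arbitrary and $K$ good. Take $\Lambda=\Z[1/p][A]$ with its tautological character, so that $\sigma_K=\mc He_K$. By Proposition \ref{prop:ind}, the identity of the colimit \eqref{eq:colim} factors through a finite stage. Since $t$ acts invertibly on the colimit, $\iota$ is a split surjection. Its kernel $\bigcup_m\ker t^m$ is then finitely generated, and so it is killed by some $t^m$. Moreover $\mc He_K=\mc Ht+\ker\iota$. Multiplying on the right by $t^m$ gives the claim.

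In general, write the simply connected cover of $G_{\rm der}$ as $\prod_i\operatorname{Res}_{E_i/E}G_i$ with $G_i$ absolutely almost simple. Discard the anisotropic factors, which do not contribute to $U$ or $U^-$. For each remaining $i$, Deligne \cite{Del} constructs an \'etale metaplectic cover whose extension $\wt G_i$ has kernel the group of roots of unity in $E_i$. By Prasad's theorem \cite{Pra}, $\wt G_i$ is the universal topological central extension of $G_i(E_i)$. So there are continuous homomorphisms $\wt G_i\to\wt G$ lifting $G_i(E_i)\to G(E)$. Their images commute, since the groups $G_i(E_i)$ are perfect.

Choose $z_i\in\wt G_i$ as above, each an $n$-th power, and let $z$ be the product of their images. Let $K\subset\wt G$ lift a deep Moy--Prasad subgroup. Let $K_i$ be the intersection of the preimage of $K$ with a fixed good subgroup of $\wt G_i$. If $K$ is small enough, each $K_i$ is good and $K^\pm=\prod_iK_i^\pm$. By the first case and \eqref{eq:tm}, for large $m$ we have
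\[e_{K^-_{i,m}}e_{K_i^+}e_{K_{i,M}}=h_i\,e_{K^-_{i,m+1}}e_{K_i^+}e_{K_{i,M}}\]
with $h_i$ in the Hecke algebra of $\wt G_i$. Push these identities of compactly supported distributions forward to $\wt G$, multiply them together, and multiply on the right by $e_{K_M}$. By \eqref{eq:tm}, we get $t^m=ht^{m+1}$ for a compactly supported $\Z[1/p]$-valued distribution $h$. Finally, replace $h$ by $e_Khe_K\in\mc H$.
\end{proof}

Let $\delta$ be the modulus character for which the inclusion of the functions supported on the big cell gives an $\wt M$-equivariant map $\sigma\to(\Ind\,\sigma)_{U^-}\otimes\delta$.

\begin{corollary}\label{cor:classical}
For all $\Lambda$ and $\zeta$, this map is the unit of an adjunction between $\Ind:D(\wt M)\to D(\wt G)$ and $V\mapsto V_{U^-}\otimes\delta$. In particular, $\Ind$ preserves compact objects.
\end{corollary}

\begin{proof}
It suffices to test on $\sigma=\sigma_{K_M}$ with $K$ as in Theorem \ref{thm:stab}. By \eqref{eq:colim} and the description of $\iota$, the map
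\[R\Hom(\Ind\,\sigma,V)\to R\Hom(\sigma,V_{U^-}\otimes\delta)\]
is, up to a unit, the natural map $R\lim(V^K,t)\to\colim(V^K,t)$. By the theorem, $V^K$ is functorially the sum of a part on which $t$ is invertible and a part killed by $t^m$. So this map is an isomorphism.
\end{proof}

\section{Compact objects and second adjointness}\label{sec:adj}

We return to an arbitrary pair $(G,\mu)$ and to either sheaf theory.

\subsection{Elementary objects}
Let $I\subset J$. Call $F\in D_\mu(\Bun_I)$ \emph{elementary for $J$} if $F=i_{c!}\sigma$, where $\sigma$ is compact and $c$ is semistable of type $+$, $-$ or $0$ relative to $J$.

\begin{lemma}\label{lem:elem}
If $F$ is elementary for $J$, then $\Eis_{IJ}F$ is compact and $\theta_{IJ}(F,-)$ is an isomorphism.
\end{lemma}

\begin{proof}
Put $\mathsf L=\Eis_{IJ}i_{c!}$ and $\mathsf R=i_c^*\CT^-_{IJ}$. As $i_c$ is open, the map $\theta_{IJ}(F,F')$ is the composite
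\[\Hom(\mathsf L\sigma,F')\to\Hom(\mathsf R\mathsf L\sigma,\mathsf RF')\xrightarrow{\ \eta\ }\Hom(\sigma,\mathsf RF').\]

In type $0$, the table of \S\ref{ss:strata} shows that $\mathsf L=i_{b!}\Ind_{\wt Q}^{\wt G_b}$ with $i_b$ open. It also shows that $\mathsf R$ is $i_b^*$ followed by the twisted Jacquet functor for $Q^-$, and that $\eta$ is the inclusion of the big cell. The claims follow from Corollary \ref{cor:classical} for $\wt G_b$, after tensoring with $\mc V$.

In type $+$, up to autoequivalences of $D(\wt G_b)\otimes\mc V$, we have $\mathsf L=i_{b\sharp}$ and $\mathsf R=i_b^*$. In type $-$ we have $\mathsf L=i_{b!}$ and, by (b) and (c), $\mathsf R=q_{b!}\pi_b^*=s_b^!\pi_b^*=i_b^!$, again up to autoequivalences. In both cases $\mathsf L$ is fully faithful and preserves compactness, and $\mathsf R$ is its right adjoint followed by an autoequivalence. So the first arrow above is an isomorphism. The second is one as well, because $\mc M_b\times_{\Bun_J}\Bun_J^b=\Bun_I^c$ by (b).
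\end{proof}

\subsection{The induction}

\begin{theorem}\label{thm:adj}
For every $I\subset\Delta$, the functor $\Eis_{I\Delta}$ preserves compact objects, and $\eta$ exhibits it as left adjoint to $\CT^-_{I\Delta}$. In particular, $\Eis_{P!}$ preserves compact objects and $\CT_{P*}\cong\CT_{P^-!}$.
\end{theorem}

\begin{proof}
Let $\mc C_I$ be the thick subcategory of compact $F\in D_\mu(\Bun_I)$ for which $\Eis_{I\Delta}F$ is compact and $\theta_{I\Delta}(F,-)$ is an isomorphism. We must show that it contains all compact objects. This is clear for $I=\Delta$. By Lemma \ref{lem:elem} and \eqref{eq:trans}, if $F$ is elementary for $J$, then
\begin{equation}\label{eq:iff}
F\in\mc C_I\iff\Eis_{IJ}F\in\mc C_J.
\end{equation}
By Proposition \ref{prop:compact}, a compact object on any $\Bun_J$ is a finite extension of objects $i_{b'!}\sigma'$ with $\sigma'$ compact. Each of these has the form $\Eis_{I'J}F'$ with $F'$ elementary of type $-$. So it suffices to show that $F=i_{c!}\sigma$ lies in $\mc C_I$, for every $I$, every semistable $c\in|\Bun_I|$ and every compact $\sigma$.

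The points $\nu_c$ lie in a fixed lattice. Fix a ball around $0$ for a Weyl-invariant norm. It contains only finitely many of these points, and we argue by induction on $\langle2\rho,\nu_c\rangle$ for $\nu_c$ in the ball. Here $2\rho$ is the sum of the positive roots.

Suppose that $\nu_c$ is antidominant, and let $J\supset I$ consist of the simple roots vanishing on it. Then $F$ is elementary of type $0$ for $J$, and $\Eis_{IJ}F$ is elementary of type $-$ for $\Delta$. Two applications of \eqref{eq:iff} give $F\in\mc C_I$.

Otherwise choose $\beta\in\Delta\setminus I$ with $\langle\beta,\nu_c\rangle>0$, and put $J=I\cup\{\beta\}$. Then $F$ is elementary of type $+$ for $J$. So $\Eis_{IJ}F$ is compact and is supported on generizations $b'$ of the image of $c$. Write it as a finite extension of objects $\Eis_{I'J}i_{c'!}\sigma'$ with $c'$ of type $-$ mapping to such a $b'$.

Each $\nu_{c'}$ is $M_J$-antidominant. By semicontinuity of Newton points, it lies in the convex hull of the orbit of $\nu_c$ under the absolute Weyl group of $M_J$, and hence in our ball. Let $\bar\nu$ be the average of this orbit. Since $\nu_c$ is $M_J$-dominant and not central in $M_J$, we have
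\[\langle2\rho,\nu_{c'}\rangle\le\langle2\rho,\bar\nu\rangle<\langle2\rho,\nu_c\rangle.\]
By induction, $i_{c'!}\sigma'\in\mc C_{I'}$. Now \eqref{eq:iff} gives first $\Eis_{IJ}F\in\mc C_J$ and then $F\in\mc C_I$.
\end{proof}

\section{The twisted ULA theorem}\label{sec:ula}

By \cite[Theorem 1.2.2]{HHS}, there is an open immersion $j:\Bun_P\to\wt{\Bun}_P$ along which $\mf p$ and $\mf q$ extend to maps $\wt{\mf p}$ and $\wt{\mf q}$. The map $\wt{\mf p}$ is proper on the preimage of each $\Bun_M^\alpha$. Put
\[\mc K=\wt{\mf p}^*\mc G-\wt{\mf q}^*\mc G_M,\]
where $\mc G_M$ is the gerbe on $\Bun_M$. By \S\ref{ss:eis}, $\mc K$ is trivialized on $\Bun_P$, so we have $j_!\Lambda\in D_{\mc K}(\wt{\Bun}_P)$.

\subsection{The gerbe on the local models}\label{ss:models}
Assume in this subsection that $G_{\rm der}$ is simply connected. The stack $\wt{\Bun}_P$ has strata ${}_\vartheta\wt{\Bun}_P$ indexed by a finitely generated free abelian monoid. The unions ${}_{\le\vartheta}\wt{\Bun}_P$ are open, and ${}_0\wt{\Bun}_P=\Bun_P$. For each $\vartheta$, \cite[Corollary 5.4.5]{HHS} provides a diagram
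\[W_0\longleftarrow W\xrightarrow{\ g\ }{}_{\le\vartheta}\wt{\Bun}_P\]
over $\Bun_M$. Here $g$ is a cohomologically smooth surjection, and $W\to W_0\to\Bun_M$ is as in Theorem \ref{thm:contract}. The section is the preimage of ${}_\vartheta\wt{\Bun}_P$, and the $\Gm$-action preserves the preimage $W'$ of $\Bun_P$.

We need three features of the construction in \cite[\S\S5.3--5.4]{HHS}.
\begin{itemize}
\item[(i)] The map $g$ factors through the Zastava space, which is the locus in $\wt{\Bun}_P\times_{\Bun_G}\Bun_{P^-}$ where the two reductions are generically transverse. So $W$ carries a $G$-bundle $\mc E$, an $M$-bundle $\mc E_M^1$ coming from $\Bun_{P^-}$, and an $M$-bundle $\mc E_M^2$ coming from $\wt{\Bun}_P$. Away from a divisor $Z$ the reductions are transverse, so there they identify $\mc E_M^1$ with $\mc E_M^2$, and $\mc E$ with the induced $G$-bundle.
\item[(ii)] The divisor $Z$ and the modification $\mc E_M^2\dashrightarrow\mc E_M^1$ are pulled back from $W_0$. Over $W_0$ there is a decomposition $Z=Z_1\sqcup Z_2$.
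\item[(iii)] For a fixed central cocharacter $\gamma$ of $M$, a point $z$ of $\Gm$ acts by regluing $\mc E$ along $Z$ by $\gamma(a_z)$. Here $a_z\in(B_Z^+)^\times$ is the Teichm\"uller lift $[z]$ on $Z_1$ and is $1$ on $Z_2$.
\end{itemize}

The $P^-$-reduction is defined on all of $W$, so it identifies $\mc G(\mc E)$ with $\mc G_M(\mc E_M^1)$. By (ii), $g^*\mc K$ is therefore the pullback of the gerbe $\mc K_0=\mc G_M(\mc E^1_M)-\mc G_M(\mc E^2_M)$ on $W_0$. Replace $W_0$ by the total space of $\mc K_0$, and $W$ by its base change. This preserves all the properties above and trivializes $g^*\mc K$. On $W'$ we now have two trivializations of $g^*\mc K$. Their difference is an $A$-torsor $\mc T$, and $g^*j_!\Lambda$ is the extension by zero of the rank one local system attached to $\mc T$ and $\zeta$.

\begin{lemma}\label{lem:equiv}
The torsor $\mc T$ is equivariant for the action of $\Gm$ on $W'$ through $z\mapsto z^n$.
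\end{lemma}

\begin{proof}
Let $S$ be affinoid and $y\in W'(S)$. The cocycle $d=\mu(\mc E_M^1)-\mu(\mc E_M^2)$ is supported on $Z$ and depends only on the image of $y$ in $W_0$. The two reductions give isomorphisms
\[\mu(\mc E_M^2)\cong\mu(\mc E)\cong\mu(\mc E_M^1).\]
Away from $Z$ both reductions come from one $M$-reduction. By the normalization in \S\ref{ss:eis}, the composite is there the isomorphism induced by the modification. So it is a trivialization $\kappa(y)$ of $d$ \emph{as a cocycle with support in $Z$}. By formal gluing, $\kappa(y)$ depends only on the restriction of the data to $\Spec B_Z^+$. The trivialization of $\mc K_0=\int_Zd$ coming from $\Bun_P$ is $\int_Z\kappa(y)$.

For $a\in(B_Z^+)^\times$, the central element $\gamma(a)$ is an automorphism of the modification $\mc E_M^2\dashrightarrow\mc E_M^1$ over $\Spec B_Z^+$. It therefore induces an automorphism of $d$, and we get a homomorphism
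\[\epsilon:(B_Z^+)^\times\to H^3_Z(\Spec B_Z^+,A(1)).\]
Let $z\in\Gm(S)$. By (iii), the restrictions of $y$ and $zy$ to $\Spec B_Z^+$ are isomorphic, by the identity on $\mc E$ and by $\gamma(a_z)$ on the two $M$-bundles. So $\kappa(zy)$ and $\kappa(y)$ differ by $\epsilon(a_z)$. Since $a_{z^n}=a_z^n$ and the target of $\epsilon$ is killed by $n$, the torsors $(z^ny)^*\mc T$ and $y^*\mc T$ are isomorphic.

Apply this with $S$ a closed perfectoid annulus containing $1$, over any affinoid perfectoid space mapping to $W'$. Annuli are geometrically connected, so there is a unique such isomorphism which is the identity at $z=1$. By uniqueness, these isomorphisms glue over $\Gm\times W'$ and satisfy the cocycle condition.
\end{proof}

\subsection{Proof of the twisted ULA theorem}

\begin{theorem}\label{thm:ula}
For all $G$ and $\mu$, the sheaf $j_!\Lambda\in D_{\mc K}(\wt{\Bun}_P)$ is $\wt{\mf q}$-ULA.
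\end{theorem}

\begin{proof}
Assume first that $G_{\rm der}$ is simply connected. We prove the claim on ${}_{\le\vartheta}\wt{\Bun}_P$ by induction on $\vartheta$. For $\vartheta=0$ it follows from the smoothness of $\mf q$. For $\vartheta>0$ we may check it on $W$. By induction, $g^*j_!\Lambda$ is ULA over $\Bun_M$ away from the section, and it is extended by zero across the section. By Lemma \ref{lem:equiv}, it is equivariant for the $n$-th power of the action, which is still totally attracting. Theorem \ref{thm:contract} completes the induction.

In general, choose a central extension $G'\to G$ by a torus $T'$ with $G'_{\rm der}$ simply connected, and pull $\mu$ back to $G'$. Let $P'$ and $M'$ be the preimages of $P$ and $M$. By \cite[\S6.3]{HHS}, the map $\wt{\Bun}_P\to\Bun_M$ is the quotient of $\wt{\Bun}_{P'}\to\Bun_{M'}$ by $\Bun_{T'}$. So the situation for $G'$ is the base change of that for $G$ along the v-cover $\Bun_{M'}\to\Bun_M$, and the ULA property descends.
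\end{proof}

\section{Applications}

\subsection{Finiteness and duality}

\begin{theorem}\label{thm:fin}
Each $\CT^\alpha_{P!}$ preserves compactness. The functor $\CT_{P*}$ and each $\Eis^\alpha_{P!}$ and $\Eis^\alpha_{P*}$ preserve admissibility.
\end{theorem}

\begin{proof}
Work over $\Bun_M^\alpha$, so that $\wt{\mf p}$ is proper. Let $\mc S^\pm$ be the sheaf $j_!\Lambda$ twisted by $\pm\mc K$. Both are $\wt{\mf q}$-ULA, by Theorem \ref{thm:ula} for $\pm\mu$. We have
\[\Eis^\alpha_{P!}=\wt{\mf p}_!(\mc S^+\otimes\wt{\mf q}^*-),\qquad \CT^\alpha_{P!}=\wt{\mf q}_!(\mc S^-\otimes\wt{\mf p}^*-).\]
By Lemma \ref{lem:kernel}, $\CT^\alpha_{P!}$ preserves compactness. Its right adjoint $\Eis^\alpha_{P*}$ therefore preserves admissibility.

The relative dual of $\mc S^+$ over $\Bun_M$ is again ULA, and its own dual is $\mc S^+$. Applied to this kernel, Lemma \ref{lem:kernel} shows that $\Eis^\alpha_{P!}$ is the right adjoint of a functor preserving compactness. So it preserves admissibility. Finally, $\CT_{P*}$ is right adjoint to $\Eis_{P!}$, which preserves compactness by Theorem \ref{thm:adj}.
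\end{proof}

For compact $F\in D_\mu(\Bun_G)$, define $\bD_{\rm BZ}F\in D_{-\mu}(\Bun_G)$ by
\[\Hom(\bD_{\rm BZ}F,F')=R\Gamma_c(\Bun_G,F\otimes F').\]
This object exists and is compact. Indeed, it suffices to treat $F=i_{b!}\sigma_K$. The right side is then $(i_b^*F')^K$ up to an invertible twist, and this is corepresented by Proposition \ref{prop:compact}.

\begin{corollary}\label{cor:dual}
The isomorphisms of Theorem \ref{thm:main}(4) hold.
\end{corollary}

\begin{proof}
The two statements about Verdier duality follow from the definitions. For the first, the projection formula and Theorem \ref{thm:adj} give
\begin{align*}
\Hom(\bD_{\rm BZ}\Eis_{P!}F,F')&=R\Gamma_c(\Bun_M,F\otimes\CT_{P!}F')\\
&=\Hom(\bD_{\rm BZ}F,\CT_{P!}F')=\Hom(\Eis_{P^-!}\bD_{\rm BZ}F,F').\qedhere
\end{align*}
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\subsection{Gluing functors}

\begin{corollary}\label{cor:glue}
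If $G$ is quasisplit, then $i_{b\sharp}$ preserves admissibility and $i_b^!$ preserves compactness.
\end{corollary}

\begin{proof}
Since $G$ is quasisplit, $b$ comes from a semistable point $c\in|\Bun_M|$ of type $+$ for a parabolic $P=MU$ of $G$. Up to invertible twists, $i_{b\sharp}=\Eis_{P!}i_{c!}$ and $i_b^!=i_c^*\CT_{P!}$. Apply Theorem \ref{thm:fin}.
\end{proof}

\begin{remark}\label{rem:sharp}
The full functor $\Eis_{P!}$ does not preserve admissibility in general. Take $\mu=0$, any $P\ne G$, and $\ell$-adic sheaves over a field $\Lambda$. There are infinitely many semistable $c\in|\Bun_M|$ of type $+$ whose images $b$ lie in the neutral component of $\Bun_G$. A suitable sum $F$ of shifted characters at these points is admissible and satisfies $\Eis_{P!}F=\bigoplus_b i_{b\sharp}\Lambda$. The dual of $(i_1^*i_{b\sharp}\Lambda)^K$ is the cohomology of $\mc M_b\times_{\Bun_G}[*/K]$. This stack is nonempty, because the image of $\pi_b$ is open and so contains the basic point of its component. Hence $(i_1^*\Eis_{P!}F)^K$ is infinite-dimensional.
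\end{remark}

\end{document}
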